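\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm,times}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Bh}{\dot B^{-1}_{\infty,\infty}}
\newcommand{\Bi}{B^{-1}_{\infty,\infty}}
\newcommand{\e}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\heat}{e^{t\Delta}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Small data for the 3D NSE beyond $BMO^{-1}$]
{On the small data problem for the 3D Navier-Stokes equations beyond $BMO^{-1}$}
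\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the theorem of Koch and Tataru extends to no critical norm $X$ strictly weaker than that of $BMO^{-1}$. Every smooth datum has an arbitrarily small smooth perturbation in $X$ whose solution follows any prescribed regular solution. Hence globally regular data are dense in $X$, while data arbitrarily small in $X$ can blow up under an arbitrarily small smooth force. We also show that every divergence-free field in $\Bi$ is the initial value of a solution, not unique in general, which is regular for all $t>0$.
\end{abstract}

\maketitle

\section{Introduction}
Consider the incompressible Navier-Stokes equations (NSE) with unit viscosity,
\begin{equation}\label{NSE}
\left\{
\begin{aligned}
&\partial_t u-\Delta u+(u\cdot\nabla)u+\nabla p=f,\qquad x\in\R^3,\ t>0,\\
&\nabla\cdot u=0,\\
&u(0)=u_0.
\end{aligned}
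\right.
\end{equation}
The force $f$ is zero unless stated otherwise. A norm on the data is called critical if it is preserved by translations and by the scaling $u_0\mapsto\mu u_0(\mu\,\cdot)$.

Fujita and Kato \cite{FK} proved that data small in $\dot H^{1/2}$ generate global regular solutions. The space was later enlarged to $L^3$, to Besov spaces of negative order (see Cannone \cite{C}), and finally to $BMO^{-1}$ by Koch and Tataru \cite{KT}. Every critical Banach space of distributions lies in $\Bh$, and hence in $\Bi$. Cheskidov and Shvydkoy \cite{CS} proved that a Leray-Hopf solution which stays small in $\Bi$ is regular, and asked for a small data theorem in this space.

Soon afterwards Bourgain and Pavlovi\'c \cite{BP} found solutions which start small in $\Bh$ and quickly become large. Germain \cite{Ger}, Yoneda \cite{Y}, and Wang \cite{W} obtained ill-posedness results in other spaces of this kind. More recently, Palasek \cite{P} constructed arbitrarily large solutions with data bounded in $BMO^{-1}$, and Coiculescu and Palasek \cite{CP} proved non-uniqueness for large data in that space. For non-uniqueness in critical Besov spaces see \cite{CLY,F}. These results rest on data designed for a particular space. Norm inflation also does not tell us which flows can come out of small data, or whether a general datum in $\Bi$ has a solution at all.

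In this paper we treat all critical norms $X$ strictly weaker than the norm of $BMO^{-1}$ at once. We prove that knowing a smooth datum to any accuracy in $X$ gives no information about the solution. Namely, given a smooth field $a$ and a regular solution $v$, there is a regular solution which starts arbitrarily close to $a$ in $X$ and, after an arbitrarily short time, stays uniformly close to $v$ (Theorem~\ref{t:main}). With $a=0$ this gives norm inflation in every such norm. With $v=0$ it shows that smooth data with global regular solutions are dense in $X$ among smooth data of any size (Corollary~\ref{c:dense}).

For the question of \cite{CS} we obtain three statements. First, as an existence theorem the small data theorem in $\Bi$ is true: every datum has a solution which is regular for $t>0$ and obeys the natural scale-invariant bounds (Theorem~\ref{t:exist}). This solution need not be of Leray-Hopf class up to $t=0$. Second, for the classical solutions with smooth data, the small data theorem is false in every $X$ once an arbitrarily small smooth force is allowed (Corollary~\ref{c:blow}). Here, and only here, we use the recent construction of a blow-up with smooth force \cite{O,LR}. Third, without a force it would imply global regularity for an open dense set of large data in $H^1$ (Corollary~\ref{c:generic}). We do not decide whether an unforced solution can blow up.

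The transfer from high to low frequencies that we use is that of \cite{BP}. Prescribing its output through the Reynolds stress is an idea from convex integration, applied to smooth solutions in \cite{CP,P}. Our difficulty is that we cannot choose the oscillations. The norm $X$ only supplies some fields which are negligible in $X$ and have a stress of order one, and this stress may be a pure pressure. We magnify these fields until their stress is constant, and then add a modulation which is small in $BMO^{-1}$. The effect is linear in the modulation, whereas the $BMO^{-1}$-norms of modulations on well separated scales add up in squares. Many small modulations therefore have a large effect at a small cost. We also borrow the defect measures of Tartar and G\'erard \cite{T,G}, the superposition of solutions on separated scales (see Gallagher \cite{Ga}), and the idea of Brandolese and Okabe \cite{BO} of cancelling the slowly decaying part of a flow by a correction that depends on its stress.

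\section{Preliminaries}

\subsection{Critical spaces}
Let $\PP$ be the Leray projector and $\PP_\xi$ its symbol. We denote by $\cH$ the space of real divergence-free fields in $H^\infty=\bigcap_m H^m(\R^3)$. The spectrum of a function is the support of its Fourier transform. Fix a radial $\chi\in C_0^\infty(B_2)$ equal to $1$ on $B_1$. We put $\lambda_q=2^q$ and $u_q=(\chi(D/\lambda_{q+1})-\chi(D/\lambda_q))u$ for $q\in\mathbb Z$. Then
\[
\|u\|_{\Bh}=\sup_{t>0}\sqrt t\,\|\heat u\|_\infty\sim\sup_q\lambda_q^{-1}\|u_q\|_\infty .
\]
The norm of $\Bi$ is the first supremum restricted to $t\le1$. For a function $z(x,t)$ let
\[
\|z\|_{\cC}^2=\sup_{x,r}\frac1{r^3}\int_0^{r^2}\!\!\int_{B_r(x)}|z|^2,
\qquad
\|z\|_K=\|z\|_{\cC}+\sup_{t>0}\sqrt t\,\|z(t)\|_\infty .
\]
Note that $\|z\|_{\cC}\lesssim\|z\|_{L^2_tL^\infty_x}$. The norm of $BMO^{-1}$ is $\|u\|_*=\|\heat u\|_{\cC}$. We will use the standard inequalities (see \cite{KT,L})
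\begin{equation}\label{emb}
\begin{gathered}
\|u\|_{\Bh}\lesssim\|u\|_*\lesssim\|u\|_{H^1},\qquad
\|u\|_*^2\lesssim\sum_q\lambda_q^{-2}\|u_q\|_\infty^2,\\
\|\PP u\|_*\lesssim\|u\|_*,\qquad \|\dv F\|_*\lesssim\|F\|_\infty .
\end{gathered}
\end{equation}
If the spectrum of $u$ lies in $\{|\xi|\ge\La\}$, then $\heat$ acts on $u$ through a kernel of $L^1$-norm $O(e^{-c\La^2t})$. So in this case
\begin{equation}\label{high}
\|\heat u\|_*+\sqrt t\,\|\heat u\|_\infty\lesssim e^{-c\La^2t}\|u\|_* .
\end{equation}

\begin{definition}
A critical norm $\|\cdot\|_X$ on $\cH$ is \emph{beyond $BMO^{-1}$} if
\[
\|u\|_{\Bh}\lesssim\|u\|_X\lesssim\|u\|_*,\qquad u\in\cH,
\]
and $\|\cdot\|_X$ is not equivalent to $\|\cdot\|_*$ on $\cH$.
\end{definition}

The first inequality holds in every critical Banach space of distributions \cite{C}. Examples of norms beyond $BMO^{-1}$ are those of $\Bh$, of $\dot F^{-1}_{\infty,s}$ with $s>2$, and of $BMO^{-1}+Y$, where $Y\supset\cH$ is any critical space whose norm does not dominate $\|\cdot\|_*$ on $\cH$.

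We call a sequence $g_n\in\cH$ \emph{oscillating} if it is bounded in $BMO^{-1}$ and the spectrum of $g_n$ lies in $\{|\xi|\ge\La_n\}$, where $\La_n\to\infty$. The stress of two fields is
\[
R(g,g')=\int_0^\infty\heat g\otimes\heat g'\,dt .
\]
For an oscillating sequence we have
\begin{equation}\label{mass}
\int_{B_r(x)}\int_0^\infty|\heat g_n|^2\lesssim r^3,\qquad r\ge\La_n^{-1},\quad x\in\R^3 .
\end{equation}
This follows from the definition of $\|\cdot\|_*$ for $t\le r^2$, and from \eqref{high} for $t\ge r^2$.

\begin{lemma}\label{l:comm}
Let $g_n$ be bounded in $\Bh$, with spectrum in $\{|\xi|\ge\La_n\}$, $\La_n\to\infty$. Let $\phi$ be a Schwartz function with compact spectrum, and $m$ a symbol which is homogeneous of degree zero and smooth for $\xi\ne0$. Then
\[
\heat m(D)(\phi g_n)-\phi\,\heat m(D)g_n\to0\quad\text{in }L^2(0,\infty;L^2\cap L^\infty).
\]
\end{lemma}
\begin{proof}
For large $n$, each nonzero block $(g_n)_q$ and its product with $\phi$ have spectrum in $\{\lambda_q/2\le|\xi|\le8\lambda_q\}$. On such functions $\heat m(D)$ acts through a kernel $k$ with $\int|y||k(y)|\,dy\lesssim\lambda_q^{-1}e^{-c\lambda_q^2t}$. So the block contributes at most
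\[
C\lambda_q^{-1}e^{-c\lambda_q^2t}\|\nabla\phi\|_p\|(g_n)_q\|_\infty\lesssim e^{-c\lambda_q^2t}
\]
to the $L^p$-norm of the difference, $p=2,\infty$. Taking the norm in $L^2_t$ and summing over $\lambda_q\gtrsim\La_n$, we get $O(\La_n^{-1})$.
\end{proof}

\subsection{Regular solutions of the 3D NSE}
All forces below are smooth in time with values in $H^\infty$. A solution is \emph{regular} on an interval $I$ if $u\in C^\infty(I;\cH)$. The following facts are classical (see \cite{L,KNSS}). Every $u_0\in\cH$ has a unique regular solution on a maximal interval. It can be continued as long as $\|u(t)\|_\infty$ is bounded, and it depends continuously on $u_0$ in $H^2$ on compact subintervals. For a fixed force, a bound in $L^\infty$ on $[t_0,T]$ implies bounds on all derivatives on $[t_1,T]$, $t_1>t_0$. A bound in $L^2\cap L^\infty$ likewise implies bounds in every $H^m$.

For $f=0$ the solution satisfies
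\begin{equation}\label{mild}
u=\heat u_0-B(u,u),\qquad
B(z,z')(t)=\int_0^te^{(t-s)\Delta}\PP\dv(z\otimes z')\,ds .
\end{equation}
Recall that
\begin{equation}\label{oseen}
\|\heat\PP\dv F\|_p\lesssim t^{-1/2}\|F\|_p,\qquad 1\le p\le\infty .
\end{equation}

\begin{theorem}[Koch, Tataru \cite{KT}]\label{t:KT}
One has
\[
\|B(z,z')\|_K+\sup_t\|B(z,z')(t)\|_*\lesssim\|z\|_K\|z'\|_K .
\]
Hence, if $\|u_0\|_*$ is small, then \eqref{mild} has a global solution with $\|u\|_K+\sup_t\|u(t)\|_*\lesssim\|u_0\|_*$. It is unique among solutions with small $K$-norm, and it is regular on $[0,\infty)$ if $u_0\in\cH$.
\end{theorem}

Two well-known supplements are included in this statement. The bound on $\|B(z,z')(t)\|_*$ follows from \eqref{emb}, since $\int_0^te^{(t-s)\Delta}|z||z'|\,ds\lesssim\|z\|_K\|z'\|_K$ pointwise (split the integral at $t/2$). Regularity holds because, by \eqref{oseen}, the Picard iterates stay bounded in $L^2\cap L^\infty$.

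\begin{theorem}[OpenAI \cite{O}; see also Lei, Ren \cite{LR}]\label{t:O}
There is a smooth compactly supported force for which the solution of \eqref{NSE} with $u_0=0$ is regular on $[0,1)$ and satisfies $\limsup_{t\to1-}\|u(t)\|_\infty=\infty$.
\end{theorem}

\section{Main result}

Throughout the rest of the paper, $X$ is a critical norm beyond $BMO^{-1}$.

\begin{theorem}\label{t:main}
Let $v$ be a regular solution of \eqref{NSE} on $[0,T]$, with or without a force. Let $a\in\cH$, $\e>0$, and $\delta\in(0,T]$. Then there is a regular solution $u$ on $[0,T]$ with the same force, such that $u(0)\in C_0^\infty(\R^3)$ and
\begin{gather}
\|u(0)-a\|_X<\e,\label{m1}\\
\|u(t)-v(t)\|_\infty+\|u(t)-v(t)\|_*<\e,\qquad t\in[\delta,T].\label{m2}
\end{gather}
Moreover, for every $t\in[0,T]$ there is $\theta\in[0,1]$ such that
\begin{equation}\label{m3}
\sqrt t\,\|u(t)-v(t)\|_\infty+\|u(t)-v(t)-\theta(a-v(0))\|_X<\e .
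\end{equation}
If $X=\Bh$, one can also have $\|u(t)-v(t)\|_2<\e$ on $[\delta,T]$.
\end{theorem}

We will obtain $u$ by adding to $v$ many small solutions which die out almost at once. The first lemma shows that a field of high frequency becomes the datum of such a solution after a quadratic correction.

\begin{lemma}\label{l:decay}
Let $h\in\cH$ have spectrum in $\{|\xi|\ge\La\}$, and let $\|h\|_*$ be less than a small absolute constant. Put $Q=e^{\Delta/\La^2}\PP\dv R(h,h)$. Then $Q\in\cH$, $\|Q\|_*\lesssim\|h\|_*^2$, and there is a global regular solution $z$ with
\begin{gather*}
\|z(0)-h-Q\|_*\lesssim\|h\|_*^3,\\
\sqrt t\,\|z(t)\|_\infty+\|z(t)\|_*\lesssim\frac{\|h\|_*}{1+\La^2t},\qquad
\|z(t)\|_2\lesssim\frac{\|h\|_2}{(1+\La^2t)^{3/2}} .
\end{gather*}
\end{lemma}
\begin{proof}
By scaling we may assume that $\La=1$. Let
\[
\|z\|_Z=\|z\|_{\cC}+\sup_t\sqrt t\,(1+t)\|z(t)\|_\infty,\qquad
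\|z\|_E=\sup_t(1+t)^{3/2}\|z(t)\|_2,
\]
and
\[
A(z,z')(t)=e^{(t+1)\Delta}\PP\dv\int_0^\infty z\otimes z'\,ds-B(z,z')(t).
\]
We claim that
\begin{equation}\label{bil}
\begin{aligned}
\|A(z,z')\|_Z+\sup_{t\ge0}(1+t)\|A(z,z')(t)\|_*&\lesssim\|z\|_Z\|z'\|_Z,\\
\|A(z,z')\|_E&\lesssim\|z\|_Z\|z'\|_E .
\end{aligned}
\end{equation}
Assume this for the moment. The heat flow $z^0=\heat h$ satisfies $\|z^0\|_Z\lesssim\|h\|_*$ by \eqref{high}, and $\|z^0\|_E\lesssim\|h\|_2$. So the iterates $z^{j+1}=z^0+A(z^j,z^j)$ converge in $Z$ and are bounded by $C\|h\|_2$ in $E$. Their limit $z$ has the stated decay, and $\|z-z^0\|_Z\lesssim\|h\|_*^2$. It solves \eqref{mild} with the datum
\[
z(0)=h+A(z,z)(0)=h+e^{\Delta}\PP\dv\int_0^\infty z\otimes z\,ds .
\]
The last integral is in $L^2$, so $z(0)\in\cH$, and $z$ is regular by Theorem~\ref{t:KT}. Since $Q=A(z^0,z^0)(0)$, the remaining statements follow from \eqref{bil}.

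It remains to prove \eqref{bil}. Normalize the norms on the right to be $1$. We take $p=\infty$ for the first inequality and $p=2$ for the second. Put
\[
F=z\otimes z',\qquad \Phi=\int_0^\infty(1+s)|F(s)|\,ds .
\]
In both cases $\|F(s)\|_p\le s^{-3}$ for $s\ge1$. If $p=\infty$, the integrals of $\Phi$ over unit balls are bounded, as the part $s\le1$ is controlled by the $\cC$-norms. If $p=2$, then $\|F(s)\|_2\le s^{-1/2}$, and $\|\Phi\|_2\lesssim1$. Thus
\[
\|e^{\tau\Delta}\Phi\|_p\lesssim1,\qquad\tau\ge1 .
\]
For $p=\infty$, this together with \eqref{emb} and Theorem~\ref{t:KT} gives $\|A\|_K+\sup_t\|A(t)\|_*\lesssim1$. For $p=2$, \eqref{oseen} gives $\sup_t\|A(t)\|_2\lesssim1$.

To obtain the decay, let $t\ge2$ and write
\[
A(t)=e^{t\Delta/4}\PP\dv G-\int_{t/2}^te^{(t-s)\Delta}\PP\dv F\,ds=I-II,
\]
where
\[
G=\int_0^{t/2}\big(e^{(3t/4+1)\Delta}-e^{(3t/4-s)\Delta}\big)F\,ds+\int_{t/2}^\infty e^{(3t/4+1)\Delta}F\,ds .
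\]
The heat kernel $k_\tau$ satisfies $k_\tau+t|\partial_\tau k_\tau|\lesssim k_{2t}$ for $\tau\in[t/4,5t/4]$. Hence $|G|\lesssim t^{-1}e^{2t\Delta}\Phi$, and $\|G\|_p\lesssim t^{-1}$. By \eqref{oseen}, $\|I\|_p\lesssim t^{-3/2}$ and $\|II\|_p\lesssim t^{-2}$. For $p=\infty$, \eqref{emb} also gives $\|I\|_*\lesssim t^{-1}$ and $\|II\|_*\lesssim t^{-2}$.
\end{proof}

The next lemma is the only place where we use that $X$ differs from $BMO^{-1}$. For a real constant matrix $M$ we write $g^M=\PP(Mg)$. Let
\[
\Sigma=\{(\xi,\alpha)\in\R^3\times\mathbb C^3:\ |\xi|=|\alpha|=1,\ \alpha\cdot\xi=0\},
\]
where the dot product is extended bilinearly to $\mathbb C^3$.

\begin{lemma}\label{l:carrier}
There are an oscillating sequence $g_n$ with $\|g_n\|_X\to0$, and a nonzero finite positive measure $\sigma$ on $\Sigma$, such that for all $M,M'$ the stress $R(g_n^M,g_n^{M'})$ converges in $\cS'$ to the constant matrix
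\begin{equation}\label{rho}
\rho(M,M')=\int_\Sigma\PP_\xi M\alpha\otimes\overline{\PP_\xi M'\alpha}\,d\sigma .
\end{equation}
If $X=\Bh$, one can also have $\|g_n\|_2=o(\La_n^3)$.
\end{lemma}
\begin{proof}
We first find an oscillating sequence with $\|g_n\|_X\to0$ for which $\tr R(g_n,g_n)$ does not tend to zero in $\cS'$. Take $\tilde g_n\in\cH$ with $\|\tilde g_n\|_*=1$ and $\|\tilde g_n\|_X\to0$. After a translation and a scaling,
\[
\int_0^1\int_{B_1}|\heat\tilde g_n|^2\ge\tfrac12 .
\]
Put $\La_n=\|\tilde g_n\|_{\Bh}^{-1/2}\to\infty$ and $g_n=\tilde g_n-\chi(D/\La_n)\tilde g_n$. Convolution with an integrable kernel is bounded in $X$ and in $BMO^{-1}$, because these norms are translation invariant and continuous on $H^1$. So $g_n$ is oscillating and $\|g_n\|_X\to0$. Also $\|g_n-\tilde g_n\|_\infty\lesssim\La_n^{-1}$, whence $\int_{B_1}\tr R(g_n,g_n)\ge1/4$ for large $n$.

For $X=\Bh$ we use instead the fields
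\[
g_n=\frac1{\sqrt n}\sum_{j=n+1}^{2n}\curl\big(\phi(x)\sin(4^jx_3)\,e_1\big),\qquad\La_n=4^n,
\]
where $\phi\neq0$ is a real Schwartz function with spectrum in $B_1$. Here $\|g_n\|_{\Bh}\lesssim n^{-1/2}$, $\|g_n\|_2\lesssim\La_n^2$, and $\|g_n\|_*\lesssim1$ by \eqref{emb}. Lemma~\ref{l:comm} and orthogonality give $\int\phi^2\tr R(g_n,g_n)\,dx\to\frac14\int\phi^4\,dx$.

In either case, by \eqref{mass} we may pass to a subsequence along which $R(g_n^M,g_n^{M'})$ converges to a bounded function $\rho(M,M';x)$, bilinear in $(M,M')$, with $\tr\rho(I,I;\cdot)\not\equiv0$. Choose a Lebesgue point $x_0$ of $\rho$ at which $\tr\rho(I,I;x_0)>0$. Replace $g_n$ by $r_ng_n(x_0+r_nx)$ and $\La_n$ by $r_n\La_n$. This preserves the critical norms and replaces each stress $R(x)$ by $R(x_0+r_nx)$. If $r_n\to0$ slowly enough, then the new sequence is oscillating and its stresses converge to the constants $\rho(M,M')=\rho(M,M';x_0)$. In the second case it also satisfies $\|g_n\|_2=o(\La_n^3)$.

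To obtain \eqref{rho}, take $\phi$ as above with $\int\phi^2=1$, and put $\gamma_n=\PP(\phi g_n)$. Lemma~\ref{l:comm} with $m(D)=\PP M\PP$ shows that $\phi\,\heat g_n^M-\heat\gamma_n^M\to0$ in $L^2_{t,x}$. By Plancherel's theorem,
\[
\rho(M,M')=\lim_n\int\phi^2R(g_n^M,g_n^{M'})\,dx
=\lim_n\int\PP_\xi M\hat\gamma_n\otimes\overline{\PP_\xi M'\hat\gamma_n}\,\frac{d\xi}{2|\xi|^2}.
\]
Let $\sigma_n$ be the image of the measure $|\hat\gamma_n|^2\,d\xi/(2|\xi|^2)$ under the map $\xi\mapsto(\xi/|\xi|,\hat\gamma_n/|\hat\gamma_n|)$. Its total mass tends to $\tr\rho(I,I)>0$. As $\Sigma$ is compact, any weak limit point of $\sigma_n$ can be taken for $\sigma$.
\end{proof}

We now modulate the sequence $g_n$. In the following lemma, what matters is that $3/5>1/2$ and $6/5>1$.

\begin{lemma}\label{l:key}
There is a subspace $\cW\subset\cH$, dense in the $H^1$-norm, with the following property. For every $w\in\cW$ and every sufficiently large integer $N$ there are global regular solutions $z_n$ and numbers $\La_n\to\infty$ such that
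\begin{equation}\label{k1}
\sqrt t\,\|z_n(t)\|_\infty+\|z_n(t)\|_*\le\frac{C_wN^{-2/5}}{1+\La_n^2t},
\end{equation}
and $z_n(0)=w/N+y_n+d_n$, where $y_n,d_n\in\cH$ and
\begin{equation}\label{k2}
y_n\to0\ \text{in }\cS',\qquad\|y_n\|_*\le C_wN^{-3/5},\qquad\|d_n\|_X\le C_wN^{-6/5}.
\end{equation}
The constant $C_w$ is independent of $N$ and $n$. If $X=\Bh$, then also $\sup_{t\ge\tau}\|z_n(t)\|_2\to0$ for every $\tau>0$.
\end{lemma}
\begin{proof}
Let $g_n$, $\rho$, and $\sigma$ be as in Lemma~\ref{l:carrier}. For a divergence-free field $\ell$ put
\[
L\ell=\PP\dv\big(\rho(M,I)+\rho(I,M)\big),\qquad M=\nabla\ell+(\nabla\ell)^T .
\]
This is a Fourier multiplier. Its symbol $L(k)$ is a real linear map of the plane $k^\perp$, even and smooth in $k\ne0$. For real $\beta\perp k$, formula \eqref{rho} gives
\begin{equation}\label{symbol}
\beta\cdot L(k)\beta=-\int_\Sigma|\PP_\xi S\alpha|^2\,d\sigma,\qquad S=k\otimes\beta+\beta\otimes k .
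\end{equation}
Fix a point $(\xi,\alpha)$ in the support of $\sigma$, and let
\[
\mathcal O=\{k\in\R^3:\ k\cdot\xi\ne0,\ k\cdot\alpha\ne0\}.
\]
This is a symmetric open set of full measure. Suppose that $k\in\mathcal O$ and that \eqref{symbol} vanishes. Then $\PP_\xi S\alpha=0$, that is,
\[
(\beta\cdot\alpha)k+(k\cdot\alpha)\beta=c\,\xi
\]
for some $c\in\mathbb C$. The product with $\alpha$ gives $\beta\cdot\alpha=0$. The product with $k$ then gives $c=0$, so $\beta=0$. Thus $L(k)$ is invertible for $k\in\mathcal O$. We define
\[
\cW=\{w\in\cH:\ \hat w\in C_0^\infty(\mathcal O)\}.
\]

Let $w\in\cW$. Then $w=L\ell$, where $\ell$ and the corresponding matrix $M(x)$ are real Schwartz functions with compact spectrum. Put $b_n=\PP(M(x)g_n)$. If $E_{ij}$ are the matrix units, Lemma~\ref{l:comm} yields
\[
\heat b_n-\sum_{i,j}M_{ij}(x)\,\heat g_n^{E_{ij}}\to0\quad\text{in }L^2_tL^\infty_x .
\]
In particular, $b_n$ is oscillating, and after halving $\La_n$ we may use the same $\La_n$ for $g_n$ and $b_n$. Let
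\[
\eta=N^{-1/5},\qquad h_n=\eta^2g_n+\eta^3b_n .
\]
Then $\|h_n\|_*\le C_w\eta^2$, and in view of \eqref{mass},
\[
R(h_n,h_n)\to\eta^4\rho\big(I+\eta M(x),I+\eta M(x)\big)\quad\text{in }\cS' .
\]

Let $z_n$ and $Q_n$ be given by Lemma~\ref{l:decay} for $h_n$. Then \eqref{k1} holds. So does the last statement of the lemma, since $\|h_n\|_2\le C_w\|g_n\|_2$. By \eqref{mass}, the functions $e^{\Delta/\La_n^2}R(h_n,h_n)$ are bounded in $L^\infty$, and they converge weak-$*$ to the limit just found. Since $\nabla\PP\psi\in L^1$ for every Schwartz field $\psi$, we may apply $\PP\dv$ to this limit. The constant $\rho(I,I)$ drops out, and
\[
Q_n\to\eta^5w+\eta^6w'\quad\text{in }\cS',\qquad w'=\PP\dv\rho(M,M)\in\cH .
\]
We set
\[
y_n=\eta^3b_n+Q_n-\eta^5w-\eta^6w',\qquad
d_n=\eta^2g_n+\eta^6w'+\big(z_n(0)-h_n-Q_n\big).
\]
Then $z_n(0)=w/N+y_n+d_n$ and $y_n\to0$ in $\cS'$. Lemma~\ref{l:decay} gives $\|y_n\|_*\le C_w\eta^3$ and $\|d_n\|_X\le\|g_n\|_X+C_w\eta^6$. Discarding finitely many terms, we obtain \eqref{k2}.
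\end{proof}

Two more lemmas allow us to add these solutions up.

\begin{lemma}\label{l:orth}
Let $y\in\cH$, $\|y_n\|_*\le\kappa$, and $y_n\to0$ in $\cS'$. Then
\[
\limsup_{n\to\infty}\|y+y_n\|_*^2\le\|y\|_*^2+\kappa^2 .
\]
\end{lemma}
\begin{proof}
The function $\heat y$ vanishes at spatial infinity, and $\|\heat y\|_\infty\lesssim(1+t)^{-3/4}$. So it can be approximated in $L^2_tL^\infty_x$, and hence in $\cC$, by bounded functions $\zeta$ with compact support in $\R^3\times(0,\infty)$. On this support $\heat y_n\to0$ uniformly. Therefore
\[
\|\zeta+\heat y_n\|_{\cC}^2\le\|\zeta\|_{\cC}^2+\kappa^2+C\int_0^\infty\|\zeta\cdot\heat y_n\|_\infty\,dt
=\|\zeta\|_{\cC}^2+\kappa^2+o(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{l:sum}
Let $U$ be a regular solution on $[0,T]$ with a force $f$. Let $z_n$ be global regular solutions without force such that
\[
\sqrt t\,\|z_n(t)\|_\infty\le c_0(1+\La_n^2t)^{-1},\qquad\La_n\to\infty,
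\]
where $c_0$ is a small absolute constant. Then for large $n$ the solution with datum $U(0)+z_n(0)$ and force $f$ is regular on $[0,T]$. It equals $U+z_n+r_n$, where
\[
\sup_{t\le T}\Big(t^{1/4}\|r_n(t)\|_{L^2\cap L^\infty}+\|r_n(t)\|_*\Big)\to0 .
\]
\end{lemma}
\begin{proof}
As long as the solution is regular, $r_n=-\int_0^te^{(t-s)\Delta}\PP\dv F\,ds$, where
\[
|F|\lesssim|U||z_n|+(|U|+|z_n|+|r_n|)|r_n| .
\]
Let $D=\sup_t\|U(t)\|_{L^2\cap L^\infty}$ and
\[
Y(\tau)=\sup_{t\le\tau}t^{1/4}e^{-\mu t}\|r_n(t)\|_{L^2\cap L^\infty}.
\]
We use $\|z_n(s)\|_\infty\le\La_n^{-1/2}s^{-3/4}$ in the first term of $F$, and $\|z_n(s)\|_\infty\le c_0s^{-1/2}$ in the second. Since
\[
\int_0^t(t-s)^{-1/2}e^{-\mu(t-s)}s^{-1/4}\,ds\lesssim\mu^{-1/2}t^{-1/4},
\]
\eqref{oseen} gives
\[
Y\le CD\La_n^{-1/2}+C(D\mu^{-1/2}+c_0)Y+CT^{1/4}e^{\mu T}Y^2
\]
with an absolute constant $C$. Take $c_0\le1/(4C)$ and $\mu=(4CD)^2+1$. As $Y$ is continuous and $Y(0)=0$, we get $Y\le4CD\La_n^{-1/2}$ for large $n$. So the solution stays bounded, and it is regular on $[0,T]$. Finally, $\|r_n(t)\|_*\lesssim\int_0^T\|F\|_\infty\,ds\to0$ by \eqref{emb}.
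\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By \eqref{emb} and the density of $\cW$ we may assume that $w=a-v(0)\in\cW$. Fix a large $N$, and take the sequence from Lemma~\ref{l:key}. We choose $N$ of its terms $z^1,\dots,z^N$ one after another, and write $z^j(0)=w/N+y^j+d^j$. Along with them we choose solutions $U^j$ and times $t_j$, starting from $U^0=v$ and $t_0=\delta$.

Suppose that $U^{j-1}$ and $t_{j-1}$ are given. By Lemma~\ref{l:sum}, \eqref{k1}, and Lemma~\ref{l:orth}, we can take $z^j$ so far along the sequence that the following holds. The solution with datum $U^{j-1}(0)+z^j(0)$ is regular on $[0,T]$ and has the form $U^j=U^{j-1}+z^j+r^j$, where
\begin{gather}
\sqrt t\,\|r^j(t)\|_{L^2\cap L^\infty}+\|r^j(t)\|_*\le N^{-2},\qquad t\in[0,T],\label{p1}\\
\sqrt t\,\|z^j(t)\|_\infty+\|z^j(t)\|_*\le N^{-2},\qquad t\ge t_{j-1},\label{p2}\\
\|y^1+\dots+y^j\|_*^2\le\|y^1+\dots+y^{j-1}\|_*^2+2C_w^2N^{-6/5}.\label{p3}
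\end{gather}
If $X=\Bh$, we also require $\|z^j(t)\|_2\le N^{-2}$ for $t\ge\delta$. Since $z^j$ is regular, we can then choose $t_j\in(0,t_{j-1})$ so that
\begin{equation}\label{p4}
\sqrt t\,\|z^j(t)\|_\infty+\|z^j(t)-z^j(0)\|_*\le N^{-2},\qquad t\le t_j .
\end{equation}

Let $u=U^N=v+\sum_j(z^j+r^j)$. The constants below do not depend on $N$. By \eqref{p3} and \eqref{k2},
\begin{equation}\label{partial}
\Big\|\sum_{i\le j}z^i(0)-\frac jNw\Big\|_X\lesssim N^{1/2}N^{-3/5}+N\cdot N^{-6/5}\lesssim N^{-1/10}.
\end{equation}
For $j=N$ this gives \eqref{m1}, if $N$ is large. Estimate \eqref{m2} and its $L^2$ version follow from \eqref{p1}, \eqref{p2}, and the additional requirement above. Next, let $t\in[t_j,t_{j-1}]$. We use \eqref{p4} for the terms with $i<j$, \eqref{k1} for $i=j$, and \eqref{p2} for $i>j$. This yields
\[
\sqrt t\,\|u(t)-v(t)\|_\infty+\Big\|u(t)-v(t)-\sum_{i<j}z^i(0)\Big\|_*\lesssim N^{-2/5}.
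\]
By \eqref{partial}, we get \eqref{m3} with $\theta=(j-1)/N$. In the same way it holds with $\theta=1$ for $t\le t_N$, and with $\theta=0$ for $t\ge t_0$.

Finally, all the norms in the statement are controlled by the $H^2$-norm. By continuous dependence, we may therefore replace $u(0)$ by a nearby divergence-free field in $C_0^\infty$.
\end{proof}

\section{Consequences for the small data problem}

We begin with two statements on classical solutions without force.

\begin{corollary}\label{c:dense}
For every $a\in\cH$ and $\e>0$ there is a divergence-free $u_0\in C_0^\infty$ with $\|u_0-a\|_X<\e$ whose solution is regular on $[0,\infty)$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{t:main} with $v=0$, $\delta=T=1$, and $\e$ small. Then apply Theorem~\ref{t:KT} to $u(1)$.
\end{proof}

\begin{corollary}\label{c:generic}
Suppose that for some $c>0$ every divergence-free $u_0\in C_0^\infty$ with $\|u_0\|_{\Bh}<c$ has a global regular solution. Then the data with a global strong solution form an open dense subset of the divergence-free fields in $H^1$.
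\end{corollary}
\begin{proof}
This set is known to be open \cite{PRST}. Let $v_0\in\cH$, and let $v$ be its solution on an interval $[0,T]$ so short that $v(T)$ is close to $v_0$ in $H^1$. Apply Theorem~\ref{t:main} with $X=\Bh$, $a=0$, $\delta=T/2$, and $\e<c$. By assumption $u(T)$ has a global regular solution. As $\e\to0$, $u(T)$ tends to $v(T)$ in $L^2$ and stays bounded in $H^2$. So it tends to $v(T)$ in $H^1$.
\end{proof}

The proof of Theorem~\ref{t:KT} works on $[0,1]$ in the presence of a force with $\sup_t\|f(t)\|_*$ small, because $\int_0^te^{(t-s)\Delta}\PP f\,ds$ is then small in $K$. In this form the theorem fails for every weaker critical norm, even if one asks only for regularity and not for an estimate. For density results on the forces that produce blow-up, see \cite{CCN}.

\begin{corollary}\label{c:blow}
Let $a\in\cH$ (for example, $a=0$), $\e>0$, and $m\in\mathbb N$. There are a divergence-free $u_0\in C_0^\infty$ and a force $f\in C^\infty([0,1];H^\infty)$ with
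\[
\|u_0-a\|_X+\sup_{t}\|f(t)\|_*+\|f\|_{C^m(\R^3\times[0,1])}<\e,
\]
whose solution is regular on $[0,1)$ and unbounded as $t\to1$.
\end{corollary}
\begin{proof}
Let $V$ and $F$ be the solution and the force from Theorem~\ref{t:O}. For small $\mu>0$ put
\[
v=\mu V(\mu x,1-\mu^2+\mu^2t),\qquad f_0=\mu^3F(\mu x,1-\mu^2+\mu^2t).
\]
Then $v$ solves \eqref{NSE} with the force $f_0$ and blows up at $t=1$. We fix $\mu$ so that $\sup_t\|f_0(t)\|_*+\|f_0\|_{C^m}<\e/2$; this quantity is $O(\mu^2)$.

Apply Theorem~\ref{t:main} to $v$ with $T=3/4$, $\delta=1/8$, and a small $\e'$ in place of $\e$. Call the resulting solution $v+r$. Let $\zeta(t)$ be smooth, equal to $1$ for $t\le1/4$ and to $0$ for $t\ge1/2$. Then $u=v+\zeta r$ coincides with $v$ for $t\ge1/2$, and it solves \eqref{NSE} with
\[
f=f_0+\zeta'r+(\zeta^2-\zeta)\dv(r\otimes r).
\]
On $[1/4,1/2]$ we have $\|r\|_\infty+\|r\|_*<\e'$, and all derivatives of $r$ are bounded independently of $\e'$. By interpolation and \eqref{emb}, $f-f_0\to0$ in both norms as $\e'\to0$.
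\end{proof}

Our last result is the existence theorem in $\Bi$.

\begin{theorem}\label{t:exist}
Let $u_0\in\Bi$ be divergence-free, and let $\e>0$. Then the unforced NSE have a solution $u$, regular on $(0,\infty)$, such that $u(t)\to u_0$ in $\cS'$ as $t\to0$, and
\[
\sup_{t>0}\sqrt t\,\|u(t)\|_\infty\le C\e,\qquad
\sup_{t>0}\|u(t)\|_{\Bi}\le C\big(\|u_0\|_{\Bi}+\e\big),
\]
where $C$ is an absolute constant.
\end{theorem}
\begin{proof}
We first approximate $u_0$. Let $b=\chi(D)u_0$ and
\[
\Psi(x)=\int_0^1s\,b(sx)\times x\,ds,\qquad\Psi_q=\curl(-\Delta)^{-1}(u_0)_q,\quad q\ge0 .
\]
Then $\curl\Psi=b$ and $\curl\Psi_q=(u_0)_q$. The quantities $\|b\|_\infty$, $|\Psi(x)|/|x|$, and $\|\Psi_q\|_\infty$ are bounded by $C\|u_0\|_{\Bi}$. Take a real Schwartz function $\phi$ with $\phi(0)=1$ and spectrum in $B_{1/2}$. Put $a_0=0$ and
\[
a_k=\curl\Big(\phi(x/k)\big(\Psi+\Psi_0+\dots+\Psi_k\big)\Big),\qquad k\ge1 .
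\]
Then $a_k\in\cH$, $a_k\to u_0$ in $\cS'$, and $\|a_k\|_{\Bi}\lesssim\|u_0\|_{\Bi}$.

We may assume that $\e$ is small. Let $\e_k=2^{-k}\e$, $U^0=0$, and $\delta_0=1$. Given a regular solution $U^{k-1}$ on $[0,1]$, choose $\delta_k\in(0,\delta_{k-1}/2]$ so that
\[
\|U^{k-1}(t)-U^{k-1}(0)\|_*\le\e_k,\qquad t\le\delta_k .
\]
Let $U^k$ be given by Theorem~\ref{t:main} with $X=\Bh$, $v=U^{k-1}$, $a=a_k$, and the parameters $\e_k$, $\delta_k$.

The sequence $U^k$ converges in $L^2\cap L^\infty$, locally uniformly on $(0,1]$. So its limit $u$ is a regular solution on $(0,1]$. By \eqref{m3} we have $\sqrt t\,\|u(t)\|_\infty\le\e$, and by \eqref{m2} we have $\|u(t)\|_*\le\e$ on $[\delta_1,1]$. Theorem~\ref{t:KT}, applied at $t=1/2$, extends $u$ to $t\ge1$ with the required bounds.

Now let $t\in[\delta_{k+1},\delta_k]$, $k\ge1$. Then $\|u(t)-U^k(t)\|_*\le\e_k$ by \eqref{m2}. By \eqref{m1} and the choice of $\delta_k$, both $U^{k-1}(0)$ and $U^{k-1}(t)$ are within $C\e_k$ of $a_{k-1}$ in $\Bh$. Hence \eqref{m3} gives
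\[
\|u(t)-(1-\theta)a_{k-1}-\theta a_k\|_{\Bh}\lesssim\e_k
\]
for some $\theta\in[0,1]$. This proves both the bound in $\Bi$ and the convergence to $u_0$.
\end{proof}

Taking $\e=\|u_0\|_{\Bi}$, we obtain the bounds expected of a small data theorem. There can be no accompanying uniqueness statement. Indeed, if $0\ne u_0\in\cH$ and $\e$ is small enough, then the solution of Theorem~\ref{t:exist} differs from the classical one.

\end{document}
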